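\documentclass[twoside,centertags]{amsart}
\usepackage[all]{xy}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathscr{A}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\Th}{\mathrm{Th}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
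\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Seq}{Seq}
\DeclareMathOperator{\Cal}{Calk}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Stable $n$-categories]{Stable $n$-categories, axioms for \\ triangulated categories, and $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define stable $n$-categories, $1\leq n\leq\infty$, by one set of axioms which gives triangulated categories for $n=1$ and stable $\infty$-categories for $n=\infty$, and we prove the properties that Antieau conjectured for such a theory. For every $n\geq 2$, we construct a triangulated category which comes from a stable $n$-category but from no stable $(n+2)$-category. We deduce that Verdier's axioms have no finite completion: the first-order laws of homotopy categories of stable $\infty$-categories do not follow from finitely many of them. On the other hand, a triangulated category with finite morphism sets comes from a stable $\infty$-category as soon as it comes from a stable $n$-category for every finite $n$. Finally, we show that the homotopy $n$-category of a stable $\infty$-category, $n\geq 2$, determines its nonconnective $K$-groups in degrees $|j|<n$.
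\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The homotopy category of a stable $\infty$-category is triangulated, but Verdier's axioms describe only part of what it inherits. Stronger axioms have been proposed by Neeman \cite{Ne}, Maltsiniotis \cite{Ma} and K\"unzer \cite{Ku}. Triangulated categories without enhancements were found by Muro, Schwede and Strickland \cite{MSS} and, over a field, by Rizzardo and Van den Bergh \cite{RV}. This leaves two questions. Which structures lie between triangulated categories and stable $\infty$-categories? And could finitely many further axioms account for everything that is true in homotopy categories?

\smallskip

The homotopy $n$-categories $\h_n\C$ of a stable $\infty$-category $\C$ suggest an answer to the first question. Antieau \cite[Conjecture 8.28]{An} conjectured that they belong to a theory of \emph{stable $n$-categories} which interpolates between the two notions. Raptis \cite{Ra} introduced higher weak colimits, showed that $\h_n\C$ has weak pushouts of order $n-1$, and listed conditions that such a theory should include \cite[6.2]{Ra}. He observed that these conditions yield a triangulated homotopy category when $n>2$, expected the same for $n=2$, and left the definition of a stable $n$-category open. Related notions are studied in \cite{NRS} in connection with Brown representability.

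\smallskip

We construct this theory and use it to answer the second question. The paper has four parts:
\begin{itemize}
\item[(a)] \emph{Stable $n$-categories.} We give the definition and prove Antieau's conjecture. (Sections \ref{sec:def}--\ref{sec:constr})
\item[(b)] \emph{Finite enhancements.} We show that no finite stage of the theory suffices to produce an enhancement. (Section \ref{sec:ex})
\item[(c)] \emph{Axioms for triangulated categories.} We prove that Verdier's axioms have no finite completion. (Section \ref{sec:ax})
\item[(d)] \emph{$K$-theory.} We recover negative $K$-groups from $\h_n\C$. (Section \ref{sec:K})
\end{itemize}

\smallskip

\noindent (a) \textbf{Stable $n$-categories.} A stable $n$-category is an additive $n$-category with an invertible suspension and a triangulation of its homotopy category, whose triangles are realized by weak pushouts of order $n-1$ (Definition \ref{def:stable}). For $n\geq 2$, the triangulation is redundant: it exists and is unique as soon as there are weak pushouts (Theorem \ref{thm:rec}). In particular, this settles the case $n=2$ mentioned above. Stable $n$-categories form a tower
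$$\St_\infty\to\cdots\to\St_n\to\St_{n-1}\to\cdots\to\St_1,$$
and we verify the four properties specified in Antieau's conjecture, together with a convergence statement (Theorem \ref{thm:antieau}):
\begin{center}
$\St_1$ consists of the triangulated categories, $\St_\infty$ consists of the \\ stable $\infty$-categories, and $\St_\infty\simeq\lim_n\St_n$.
\end{center}

\smallskip

\noindent (b) \textbf{Finite enhancements.} An \emph{$n$-enhancement} of a triangulated category $T$ is a stable $n$-category $\A$ with an exact equivalence $\h_1\A\simeq T$. For $n=\infty$ we simply speak of an enhancement. Our main example is the following (Theorem \ref{thm:ex}):
\begin{center}
For every $n\geq 2$, there is a triangulated category $T_n$ which has \\ an $n$-enhancement and no $(n+2)$-enhancement.
\end{center}
The idea of gluing two categories along a partially coherent functor, with an obstruction in the Hochschild cohomology of a field of rational functions, is due to Rizzardo and Van den Bergh \cite{RV}, who work with $A_n$-categories. Our example is different. Its obstruction is visible in every stable $(n+2)$-category, with no linearity assumption, and it persists in ultrapowers. We do not decide whether $T_n$ has an $(n+1)$-enhancement.

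\smallskip

\noindent (c) \textbf{Axioms for triangulated categories.} Let $\Th_n$ be the set of first-order sentences, in the language of triangulated categories, which hold whenever there is an $n$-enhancement. Thus $\Th_1$ consists of the consequences of Verdier's axioms, and $\Th_\infty$ of all laws of homotopy categories of stable $\infty$-categories. We prove that $\Th_\infty=\bigcup_{n<\infty}\Th_n$ and that this union does not stabilize. As a result (Theorem \ref{thm:ax}):
\begin{center}
No finite set of sentences in $\Th_\infty$ implies all of $\Th_\infty$.
\end{center}
Under a finiteness assumption, the whole hierarchy does characterize the existence of an enhancement (Theorem \ref{thm:finite}):
\begin{center}
A triangulated category with finite morphism sets has an enhancement \\ if and only if it has an $n$-enhancement for every finite $n$.
\end{center}

\smallskip

\noindent (d) \textbf{$K$-theory.} Antieau also conjectured that $\h_n\C$ determines the nonconnective $K$-theory $\KK(\C)$ in degrees $<n$ \cite[Conjecture 8.35]{An}. Raptis proved the connective statement \cite[Corollary 6.11]{Ra}. We extend it into negative degrees (Theorem \ref{thm:K}):
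\begin{center}
For $n\geq 2$, the $n$-category $\h_n\C$ determines $\KK_j(\C)$ for $|j|<n$.
\end{center}
We make no claim about the degrees $j\leq -n$.

\section{Stable $n$-categories}\label{sec:def}

\subsection{Weak pushouts}
By an \emph{$n$-category} we mean an $\infty$-category with $(n-1)$-truncated mapping spaces. Categories are small, except for those of spectra, modules and presheaves. The functor $\h_n$ is left adjoint to the inclusion of $n$-categories. It truncates mapping spaces and preserves products. We write $[x,y]=\pi_0\Map(x,y)$ and $\square=\Delta^1\times\Delta^1$. A map of spaces is \emph{$t$-connected} if its fibers are $(t-1)$-connected.

A square with span $b\leftarrow a\to c$ and final vertex $d$ is a \emph{weak pushout of order $t\geq 0$} if the comparison map
$$\Map(d,w)\to\Map(b,w)\times_{\Map(a,w)}\Map(c,w)$$
is $t$-connected for every object $w$. We will use the following facts from \cite[Propositions 3.4, 3.9 and 3.20]{Ra}.
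\begin{itemize}
\item[(W1)] Every morphism from the span of a weak pushout to the span of another square extends to a morphism of squares. If $t\geq 1$, the full subcategory of cocones on a fixed span which are weak pushouts of order $t$ is either empty or a connected $\infty$-groupoid.
\item[(W2)] The functor $\A\to\h_k\A$ sends weak pushouts of order $t$ to weak pushouts of order $\min(t,k-1)$.
\end{itemize}

\begin{lemma}\label{lem:paste}
Let $\A$ have weak pushouts of order $t\geq 1$. Consider two adjacent squares in $\A$, of which the left one is a weak pushout of order $t$. Then the right square is a weak pushout of order $t$ if and only if the outer rectangle is.
\end{lemma}
\begin{proof}
The comparison map of the rectangle is the composite of the comparison map of the right square with a base change of that of the left square. This proves one implication. For the other, choose a weak pushout of the right span and map it to the right square. On outer rectangles we obtain a morphism between two weak pushouts of the same span, which is an equivalence by (W1).
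\end{proof}

In an $n$-category, a \emph{weak pushout} will mean one of order $n-1$ unless another order is specified. A weak pushout in which $c$ is a zero object is a \emph{weak cofiber sequence}. Weak pullbacks and weak fiber sequences are defined dually.

An additive $\infty$-category $\A$ embeds fully faithfully into the stable $\infty$-category of additive functors from $\A^{\mathrm{op}}$ to spectra \cite[C.1.5]{SAG}. This provides connective mapping spectra $\map(x,y)$ with underlying spaces $\Map(x,y)$. A square in $\A$ amounts to a sequence $a\to b\oplus c\to d$ with a nullhomotopy of the composite. The square is a weak pushout (pullback) exactly when this is a weak cofiber (fiber) sequence.

\subsection{The definition}
Fix $1\leq n\leq\infty$.

\begin{definition}
A \emph{suspension} on a pointed $n$-category $\A$ is a functor $\sigma\colon\A\to\A^\square$, with an identification of its initial vertex with the identity functor, such that each $\sigma(x)$ is a weak pushout of the form
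$$\xymatrix@=14pt{x\ar[r]\ar[d]&0\ar[d]\\0\ar[r]&\Sigma x}$$
and the resulting functor $\Sigma\colon\A\to\A$ is an equivalence.
\end{definition}

The comparison map $\Map(\Sigma x,w)\to\Omega\Map(x,w)$ is then $(n-1)$-connected. By iteration we obtain isomorphisms, natural in both variables,
\begin{equation}\label{eq:pi}
\pi_i\Map(x,w)\cong[\Sigma^ix,w],\qquad 0\leq i<n.
\end{equation}
A \emph{triangle diagram} on a morphism $f\colon x\to y$ is a diagram
\begin{equation}\label{eq:tri}
\vcenter{\xymatrix@=16pt{x\ar[r]^f\ar[d]&y\ar[r]\ar[d]^g&0\ar[d]\\0\ar[r]&z\ar[r]_-h&\Sigma x}}
\end{equation}
in which both squares are weak pushouts and the outer rectangle is equivalent to $\sigma(x)$ relative to $x$ and $\Sigma x$. It has an underlying triangle $(f,g,h)$ in $\h_1\A$.

\begin{definition}\label{def:stable}
A \emph{stable $n$-category} is an additive $n$-category $\A$ with a suspension $\sigma$ and a triangulation $\T$ of $(\h_1\A,\Sigma)$, such that every morphism extends to a triangle diagram whose underlying triangle is in $\T$.

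An \emph{exact functor} is a functor $F\colon\A\to\B$ with an equivalence $F\sigma\simeq\sigma F$, extending the identity on initial vertices, such that $\h_1F$ is an exact functor of triangulated categories.
\end{definition}

\subsection{The case $n\geq 2$}
The next proof follows Lurie's argument for stable $\infty$-categories \cite[1.1.2]{HA}. The point is that weak pushouts of order $1$ are enough for it.

\begin{theorem}\label{thm:rec}
Let $n\geq 2$ and let $\A$ be an additive $n$-category with weak pushouts and a suspension. Then there is a unique triangulation which makes $\A$ a stable $n$-category. It consists of the triangles isomorphic to those which underlie triangle diagrams.
\end{theorem}
\begin{proof}
Let $Q$ be a square with initial vertex $x$, final vertex $w$, and zero objects at the other two vertices. It defines a loop in $\Map(x,w)$ and hence, by \eqref{eq:pi}, a morphism $\langle Q\rangle\in[\Sigma x,w]$. This has three properties.
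\begin{itemize}
\item[(1)] $Q$ is a weak pushout if and only if $\langle Q\rangle$ is invertible. Indeed, $\langle Q\rangle$ is the final component of a morphism $\sigma(x)\to Q$, so (W1) applies.
\item[(2)] Transposing $Q$ reverses the loop, so it changes the sign of $\langle Q\rangle$.
\item[(3)] If $Q\to Q'$ is a morphism of such squares, with initial component $a$ and final component $b$, then $b\circ\langle Q\rangle=\langle Q'\rangle\circ\Sigma a$. This is the naturality of \eqref{eq:pi}.
\end{itemize}
By Lemma \ref{lem:paste} and (1), any diagram of the shape \eqref{eq:tri} in which both squares are weak pushouts becomes a triangle diagram once its final vertex is identified with $\Sigma x$ by means of the outer rectangle. We check Verdier's axioms for the class of triangles in the statement.

\emph{Existence.} Forming two weak pushouts extends any morphism to a triangle diagram. For an identity morphism we may take $z=0$.

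\emph{Morphisms.} A commutative square in $\h_1\A$ lifts to a morphism $(a,b)\colon f\to f'$ in $\A^{\Delta^1}$. Applying (W1) to the left square and then to the right square extends it to a morphism of triangle diagrams. Its final component is $\Sigma a$ by (3).

\emph{Rotation.} Extend a triangle diagram by one more weak pushout:
$$\xymatrix@=14pt{x\ar[r]^f\ar[d]&y\ar[r]\ar[d]^g&0\ar[d]\\0\ar[r]&z\ar[r]^-h\ar[d]&\Sigma x\ar[d]^k\\&0\ar[r]&y'.}$$
The upper rectangle maps to the right-hand rectangle $Q'$, so $k=\langle Q'\rangle\circ\Sigma f$ by (3). The transpose of the right-hand part is a triangle diagram on $g$. By (2), its underlying triangle is $(g,h,-\Sigma f)$. Rotation in the opposite direction is a formal consequence of the other axioms \cite[\S 2]{May}.

\emph{Octahedra.} Given composable morphisms $f$ and $g$, adjoin zero objects and weak pushouts one at a time to obtain a diagram
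$$\xymatrix@=14pt{
x\ar[r]^f\ar[d]&y\ar[r]^g\ar[d]^p&z\ar[r]\ar[d]&0\ar[d]\\
0\ar[r]&u\ar[r]\ar[d]&v\ar[r]\ar[d]&x'\ar[r]\ar[d]&0\ar[d]\\
&0\ar[r]&w\ar[r]&y'\ar[r]&u'.}$$
All its rectangles are weak pushouts by Lemma \ref{lem:paste}. Three of them identify $x',y',u'$ with $\Sigma x,\Sigma y,\Sigma u$. By (3), the morphisms $x'\to y'\to u'$ then become $\Sigma f$ and $\Sigma p$. The diagram contains triangle diagrams on $f$, $gf$, $g$ and $u\to v$, and its commutativity gives the relations required in the octahedral axiom. This suffices, because the triangle on a given morphism is unique up to isomorphism.

Finally, any two triangle diagrams on the same morphism are equivalent by (W1). So every triangulation as in Definition \ref{def:stable} contains the one just constructed, and is therefore equal to it.
\end{proof}

Conversely, a stable $n$-category has weak pushouts, since it is additive and has weak cofibers.

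\begin{proposition}\label{prop:dual}
Let $n\geq 2$.
\begin{itemize}
\item[(a)] A stable $n$-category has weak pullbacks, and these are precisely the weak pushouts.
\item[(b)] Exact functors between stable $n$-categories preserve weak pushouts.
\end{itemize}
\end{proposition}
\begin{proof}
(a) Consider a triangle diagram \eqref{eq:tri} and an object $t$. Put $M=\Map(t,-)$, and let $F$ be the fiber of $M(y)\to M(z)$. The two squares induce maps
$$M(x)\xrightarrow{\iota}F\xrightarrow{\rho}\Omega M(\Sigma x).$$
We claim that $\iota$ is $(n-1)$-connected. By the naturality of $\sigma$, the composite $s_x=\rho\iota$ is the map $\Map(t,x)\simeq\Map(\Sigma t,\Sigma x)\to\Omega\Map(t,\Sigma x)$. So it is bijective on $\pi_i$ for $i\leq n-2$.

For $i<n$, the functor $\pi_iM=[\Sigma^it,-]$ is homological. Hence every $\xi\in\pi_iF$ has the form $\iota a+\partial c$, with $a\in\pi_iM(x)$ and $c\in\pi_{i+1}M(z)$. If $i=n-1$, then $c=0$, so $\iota$ is surjective on $\pi_{n-1}$.

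Let $i\leq n-2$ and suppose that $\rho\xi=0$, that is, $s_xa=-h_*c$. Then $s_yf_*a=(\Sigma f)_*s_xa=0$, because $\Sigma f\circ h=0$. Thus $f_*a=0$, and so $\xi=\partial c'$ for some $c'$. Now $h_*c'=\rho\xi=0$, so $c'$ comes from $\pi_{i+1}M(y)$ and $\xi=0$. Therefore $\rho$ is injective on $\pi_i$, and $\iota$ is bijective on $\pi_i$.

We have shown that weak cofiber sequences are weak fiber sequences. By rotation, every morphism is the second morphism of a weak cofiber sequence. So weak fibers exist, and by their uniqueness every weak fiber sequence is a weak cofiber sequence.

(b) Let $D$ be a triangle diagram on $f$, and choose a triangle diagram $D'$ on $Ff$. By (W1), the identity of $Ff$ extends to a morphism $D'\to FD$. The outer rectangle of $FD$ is $\sigma(Fx)$, so this morphism is the identity on $\Sigma Fx$. It therefore induces a morphism of distinguished triangles which is the identity at two vertices. Hence it is an equivalence. So $F$ preserves weak cofiber sequences, and it is additive.
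\end{proof}

\begin{remark}
For $n\geq 2$, stable $n$-categories are thus exactly the triples that satisfy the conditions listed in \cite[6.2]{Ra}. Indeed, those conditions imply additivity. The bijections $[\Sigma x,w]\cong\pi_1\Map(x,w)$ make the morphism sets of $\h_1\A$ into groups with bilinear composition. These groups are abelian because finite coproducts exist.
\end{remark}

\subsection{Antieau's conjecture}
Consider pairs $(\A,\sigma)$, where $\sigma\colon\A\times\square\to\A$ is a functor which extends the identity on $\A\times\{(0,0)\}$. They are the left modules over the monoidal $\infty$-category freely generated by the pointed $\infty$-category $(\square,(0,0))$, so they form an $(\infty,2)$-category. The $\infty$-category of morphisms $(\A,\sigma)\to(\B,\sigma)$ is the equalizer of
\begin{equation}\label{eq:eq}
\Fun(\A,\B)\rightrightarrows\Fun(\A,\B^\square),\qquad F\mapsto F\sigma,\quad F\mapsto\sigma F,
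\end{equation}
formed over $\Fun(\A,\B)$. Let $\St_n$ be the $(\infty,2)$-category whose objects are the stable $n$-categories and whose $\infty$-categories of morphisms are the full subcategories of these equalizers spanned by the exact functors. Statements (i)--(iv) below are the properties in \cite[Conjecture 8.28]{An}, as recalled in \cite[6.2]{Ra}.

\begin{theorem}\label{thm:antieau}
Let $1\leq k\leq n\leq\infty$.
\begin{itemize}
\item[(i)] $\St_n$ is enriched in $n$-categories, and it has a forgetful functor to $n$-categories.
\item[(ii)] The homotopy $k$-category defines a functor $\h_k\colon\St_n\to\St_k$.
\item[(iii)] $\St_\infty$ is equivalent to the $(\infty,2)$-category of stable $\infty$-categories, exact functors and natural transformations.
\item[(iv)] $\St_1$ is equivalent to the $2$-category of triangulated categories, exact functors and natural transformations compatible with suspension.
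\item[(v)] The functor $\St_\infty\to\lim_{n<\infty}\St_n$ is an equivalence.
\end{itemize}
\end{theorem}
\begin{proof}
(i) The equalizer of \eqref{eq:eq} is a limit of $n$-categories.

(ii) The enriched functor $\h_k$ preserves products and $\h_k\square=\square$, so it acts on pairs $(\A,\sigma)$. It preserves additivity. By (W2), it preserves suspensions and triangle diagrams. It does not change $\h_1$.

(iii) A pointed $\infty$-category with pushouts and invertible suspension is stable \cite[Corollary 1.4.2.27]{HA}. If $\B$ is stable, evaluation at the initial vertex is an equivalence from the full subcategory of suspension squares in $\B^\square$ to $\B$. So $\sigma$ exists, and a functor which preserves finite colimits commutes with $\sigma$ in an essentially unique way. Now use Theorem \ref{thm:rec} and Proposition \ref{prop:dual}(b).

(iv) On a pointed ordinary category, a suspension is just an autoequivalence $\Sigma$. An equivalence $F\sigma\simeq\sigma F$ is an isomorphism $F\Sigma\cong\Sigma F$. In a distinguished triangle each morphism is a weak cokernel of the previous one, so every distinguished triangle underlies a triangle diagram.

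(v) We have $\Fun(\A,\B)\simeq\lim_n\Fun(\h_n\A,\h_n\B)$, because Postnikov towers of spaces converge. The same then holds for the equalizers \eqref{eq:eq}, and exactness is a condition on $\h_1$. This gives full faithfulness.

Let $(\A_n)$ be a compatible family and put $\A=\lim_n\A_n$. Its mapping spaces are limits of Postnikov towers, so $\h_n\A\simeq\A_n$. The $\infty$-category $\A$ is additive and inherits $\sigma$, with $\Sigma$ invertible. A square in $\A$ which is a weak pushout in every $\A_n$ is a pushout. This applies to the squares $\sigma(x)$. Given a span in $\A$, its weak pushouts in $\A_n$, $n\geq 2$, form a tower of connected spaces. Such a tower has a nonempty limit. So $\A$ has pushouts and is stable.
\end{proof}

\section{Constructions of stable $n$-categories}\label{sec:constr}

\subsection{Gluing}
Let $f\colon\A\to\B$ be an exact functor between stable $n$-categories. We write $\G(f)=\A\times_\B\B^{\Delta^1}$ for the $n$-category of triples $(a,b,u\colon fa\to b)$. Its mapping spaces are
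\begin{equation}\label{eq:comma}
\Map(a,a')\times_{\Map(fa,b')}\Map(b,b').
\end{equation}

\begin{proposition}\label{prop:glue}
If $n\geq 3$, then $\h_{n-1}\G(f)$ is a stable $(n-1)$-category, with suspension defined componentwise. The functor $j\colon\h_1\B\to\h_1\G(f)$, $b\mapsto(0,b,0)$, is exact and fully faithful.
\end{proposition}
\begin{proof}
$\G(f)$ is additive. Since $f$ commutes with $\sigma$, it inherits a functor $\sigma$, with $\Sigma$ invertible.

Consider a square in $\G(f)$ whose components in $\A$ and $\B$ are weak pushouts. The image under $f$ of the first component is also a weak pushout, by Proposition \ref{prop:dual}(b). By \eqref{eq:comma}, the comparison map of the square is a pullback of three $(n-1)$-connected maps. So the square is a weak pushout of order $n-2$.

Every span in $\G(f)$ extends to such a square: choose weak pushouts in $\A$ and $\B$, and use (W1) to map $f$ of the first one to the second. By (W2), the $(n-1)$-category $\h_{n-1}\G(f)$ has weak pushouts and a suspension, so Theorem \ref{thm:rec} applies. The functor $j$ preserves triangle diagrams, and it is fully faithful by \eqref{eq:comma}.
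\end{proof}

\subsection{Exact functors out of vector spaces}
The next lemma supplies functors to glue along. The use of filtered modules is borrowed from Pstr\k{a}gowski's approach to algebraicity theorems \cite{Ps}.

\begin{lemma}\label{lem:exotic}
Let $d\geq 1$ and let $R$ be a connective $\mathbb{E}_1$-ring such that $K=\pi_0R$ is a field and $\pi_iR=0$ for $0<i<d$. Then there is an exact functor $\h_d\Perf(K)\to\h_d\Perf(R)$ which sends $K$ to $R$ and induces the identity on their endomorphism rings $K$.
\end{lemma}
\begin{proof}
For a sequence $X\colon(\mathbb{Z},\leq)\to\mathrm{Mod}_R$ of right $R$-modules, put $X\langle i\rangle_m=X_{m+i}$. Regard $R$ as the sequence which is $R$ for $m\geq 0$ and zero for $m<0$. Then $\map(R\langle i\rangle,R\langle j\rangle)$ is $R$ for $j\geq i$ and zero for $j<i$.

Let $\E$ be the full subcategory of finite sums of the objects $\Sigma^iR\langle i\rangle$, $i\in\mathbb{Z}$. Composing the suspension square of $X$ with the natural map $\Sigma X\to\Sigma X\langle 1\rangle$ defines a functor $\sigma\colon\E\to\E^\square$. The colimit functor and base change give additive functors
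$$c\colon\E\to\Perf(R),\qquad q=c(-)\otimes_RK\colon\E\to\Perf(K).$$
Both send the squares $\sigma(X)$ to pushouts, so both commute with $\sigma$.

The functor $q$ is essentially surjective. On $\pi_k\Map(\Sigma^iR\langle i\rangle,\Sigma^jR\langle j\rangle)$ it induces $\pi_{k+i-j}R\to\pi_{k+i-j}K$ if $j\geq i$, and $0\to\pi_{k+i-j}K$ if $j<i$. For $0\leq k<d$ these maps are bijective. So $\h_dq$ is an equivalence, and we take the functor $\h_dc\circ(\h_dq)^{-1}$.

This functor is additive and commutes with $\sigma$. It is exact because every distinguished triangle in $\h_1\Perf(K)$ is a sum of rotations of triangles on identity morphisms.
\end{proof}

\subsection{Ultraproducts}
Let $\U$ be an ultrafilter on a set $I$. As in \cite{BSS}, the ultraproduct of $\infty$-categories $(\A_i)_{i\in I}$ is $\prod_\U\A_i=\colim_{U\in\U}\prod_{i\in U}\A_i$.

\begin{proposition}\label{prop:ultra}
Let $\A_i$ be a stable $n_i$-category for each $i\in I$, and let $n\in\{1,2,\ldots,\infty\}$ be the limit of the $n_i$ along $\U$. Then $\prod_\U\A_i$ is a stable $n$-category. Its triangulated homotopy category is $\prod_\U\h_1\A_i$.
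\end{proposition}
\begin{proof}
Products and filtered colimits commute with mapping spaces, homotopy groups, $\h_1$, finite limits, and functor categories out of finite posets. So $\A=\prod_\U\A_i$ is an additive $n$-category with $\h_1\A=\prod_\U\h_1\A_i$, and it inherits $\sigma$, with $\Sigma$ invertible.

A family of weak pushouts in the $\A_i$ gives a square whose comparison maps are $(k-1)$-connected for every finite $k\leq n$. This square is therefore a weak pushout in $\A$. Hence $\sigma$ is a suspension, and families of triangle diagrams give triangle diagrams. Finally, an ultraproduct of triangulations is a triangulation.
\end{proof}

\section{Triangulated categories with finite enhancements}\label{sec:ex}

\begin{theorem}\label{thm:ex}
For every finite $n\geq 2$, there is a $\Q$-linear triangulated category $T_n$ which has an $n$-enhancement, and such that neither $T_n$ nor any of its ultrapowers has an $(n+2)$-enhancement.
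\end{theorem}

Throughout this section, $d=n+1$ and $r=d+2$.

\subsection{A bimodule which does not split}
Let $K$ be a field of characteristic zero with derivations $\partial_1,\ldots,\partial_r$ and elements $x_1,\ldots,x_r$ such that $\partial_ix_j=\delta_{ij}$. Tensor products are over $\Q$.

Let $\Lambda$ be the basic finite-dimensional $K$-algebra whose right modules are the cochain complexes $V=(V^1\to\cdots\to V^r)$ of $K$-vector spaces. Let $S_i$ be the simple module concentrated in degree $i$, and let $P_i$ be its projective cover. Thus $\Hom(P_i,V)=V^i$ and $P_r=S_r$. The algebra $\Lambda$ has finite global dimension. The module $S_1$ has the minimal projective resolution
$$0\to P_r\to\cdots\to P_2\to P_1\to S_1\to 0,$$
of length $d+1$, so that
\begin{equation}\label{eq:ext}
\Ext^{i}_\Lambda(S_1,V)=H^{i+1}(V).
\end{equation}
A $K$-$\Lambda$-bimodule is a complex of $K$-bimodules. We regard $S_1$ as a bimodule with equal left and right actions of $K$. We define a second bimodule $J$ as follows. Let $J^i=K\oplus K$, with the scalar right action and the left action
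$$a\cdot(u,v)=(au+\partial_i(a)v,\ av).$$
All differentials are $(u,v)\mapsto(v,0)$. The cohomology of $J$ vanishes except for $H^1(J)$ and $H^r(J)$. Both are isomorphic to the diagonal bimodule $K$.

\begin{lemma}\label{lem:zero}
The forgetful map $\Ext^{d+1}_{K\otimes\Lambda}(S_1,J)\to\Ext^{d+1}_\Lambda(S_1,J)$ is zero.
\end{lemma}
\begin{proof}
The resolution of $S_1$ is a resolution by bimodules. It identifies the source with the group of morphisms $K\to J$ in the derived category of $K$-bimodules, where $K$ is placed in degree $r$. Under \eqref{eq:ext}, the forgetful map sends such a morphism to its effect on $H^r$. If this effect is nonzero, it is an isomorphism. In that case the Yoneda class $\theta\in\Ext^r_{K\otimes K}(K,K)$ of
$$0\to K\to J^1\to\cdots\to J^r\to K\to 0$$
vanishes.

This sequence is spliced from the extensions $0\to K\to J^i\to K\to 0$, which represent the derivations $\partial_i$. So, up to sign, $\theta$ is represented by the Hochschild cocycle $(a_1,\ldots,a_r)\mapsto\partial_1(a_1)\cdots\partial_r(a_r)$. The functional
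$$c\mapsto\sum_{\pi\in\mathfrak{S}_r}\mathrm{sgn}(\pi)\,c(x_{\pi(1)},\ldots,x_{\pi(r)})$$
vanishes on coboundaries, because $K$ is commutative. It takes the value $1$ on this cocycle. Hence $\theta\neq 0$.
\end{proof}

\subsection{The obstruction}
Given an object $P$ of a triangulated category, we write $H_i(z)$ for the right $\End(P)$-module $\Hom(\Sigma^iP,z)$.

\begin{proposition}\label{prop:obs}
Let $T$ be a triangulated category with objects $P,E,Y$ and a morphism $g\colon Y\to E$ which satisfy the following conditions.
\begin{itemize}
\item[(a)] $\End(P)=\Lambda$ and $\End(E)=K$. Moreover, $\Hom(\Sigma^iP,P)=0$ for $i\neq 0$, and $\Hom(\Sigma^iE,E)=0$ for $i>0$.
\item[(b)] $H_0(E)\cong S_1$ and $H_d(E)\cong J$ as $K$-$\Lambda$-bimodules, and $H_i(E)=0$ for $0<i<d$.
\item[(c)] There are distinguished triangles $\Sigma^{i-1}Q_i\to Y_{i-1}\to Y_i\to\Sigma^iQ_i$ for $1\leq i\leq d$, where $Y_0$ and the $Q_i$ are direct summands of $P$ and $Y_d=Y$.
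\item[(d)] $H_i(Y)=0$ for $0<i<d$, the map $H_0(g)$ is bijective, and $H_d(g)$ is injective on $H^r$.
\end{itemize}
Then $T$ has no $(d+1)$-enhancement.
\end{proposition}
\begin{proof}
Suppose that $T=\h_1\A$ for a stable $(d+1)$-category $\A$. By (a) and \eqref{eq:pi}, the ring spectra $\map(P,P)$ and $\map(E,E)$ are discrete, equal to $\Lambda$ and $K$. So $U=\map(P,-)$ is a functor from $\A$ to the derived $\infty$-category of $\Lambda$. We have $\pi_iU=H_i$ for $0\leq i\leq d$, and $\pi_iU=0$ otherwise.

The module $UE$ has two homotopy groups, so it has a $k$-invariant
$$\kappa_E\in\Ext^{d+1}_\Lambda(S_1,J).$$
Composition with endomorphisms of $E$ makes $UE$ a $K$-$\Lambda$-bimodule spectrum. Since both rings are rational, this is an object of the derived $\infty$-category of $K\otimes\Lambda$. Lemma \ref{lem:zero} therefore shows that $\kappa_E=0$.

We show by induction on $i\leq d$ that $UY_i$ is represented by a complex of projective modules in degrees $0,\ldots,i$. This is clear for $i=0$. The $i$-th triangle in (c) is realized by a weak cofiber sequence, which is a weak fiber sequence by Proposition \ref{prop:dual}. The map $UY_{i-1}\to UY_i$ is surjective on $\pi_0$, because $\Hom(P,\Sigma^iQ_i)=0$. Its fiber is thus connective, and the map from $U\Sigma^{i-1}Q_i$ to this fiber is $d$-connected. Consequently,
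$$\mathrm{cofib}\big(U\Sigma^{i-1}Q_i\to UY_{i-1}\big)\longrightarrow UY_i$$
is $(d+1)$-connected. Here $U\Sigma^{i-1}Q_i$ is a projective module placed in degree $i-1$. So the source is a complex of projective modules in degrees $0,\ldots,i$. Both source and target are $d$-truncated, and hence the map is an equivalence.

By (d), the module $UY$ has homotopy only in degrees $0$ and $d$, with $\pi_0UY\cong S_1$. Its $k$-invariant $\kappa_Y\in\Ext^{d+1}_\Lambda(S_1,H_dY)$ is nonzero. Otherwise $S_1$ would be a retract of $UY$ and would have projective dimension at most $d$. The naturality of $k$-invariants gives $\kappa_E=H_d(g)_*\kappa_Y$. By \eqref{eq:ext} and (d), this class is nonzero, a contradiction.
\end{proof}

\subsection{The example}
\begin{proof}[Proof of Theorem \ref{thm:ex}]
Take $K=\Q(x_1,\ldots,x_r)$ with its partial derivatives. Let $Y\in\Perf(\Lambda)$ be the complex $P_{r-1}\to\cdots\to P_1$, in homological degrees $d,\ldots,0$. Its homology is $S_1$ in degree $0$ and $S_r$ in degree $d$. The element $(0,1)\in J^r$ defines a $\Lambda$-linear map $S_r\to J$, which is bijective on $H^r$. Let $M$ be the pushout of
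$$Y\leftarrow\Sigma^dS_r\to\Sigma^dJ$$
in $\Perf(\Lambda)$. Then $M$ has homology $S_1$ in degree $0$ and $J$ in degree $d$. Let $\kappa\in H^r(J)$ be its $k$-invariant.

By the functoriality of Postnikov truncations,
$$\Map(M,M)\simeq\End_\Lambda(S_1)\times_{\Map(S_1,\Sigma^{d+1}J)}\End_\Lambda(J).$$
We have $\pi_i\Map(S_1,\Sigma^{d+1}J)=H^{r-i}(J)=0$ for $0<i\leq d$. It follows that $\pi_i\Map(M,M)=0$ for $0<i<d$. It also follows that $[M,M]$ is the ring of pairs $(\alpha,\beta)$ of endomorphisms of $S_1$ and $J$ with $\kappa\alpha=\beta\kappa$.

The left and right actions of $K$ on $H^r(J)$ agree. Therefore the left actions of $K$ on $S_1$ and $J$ define a ring homomorphism $K\to[M,M]$. Form the pullback of $\mathbb{E}_1$-rings
$$R=\tau_{\geq 0}\map(M,M)\times_{[M,M]}K.$$
This ring acts on $M$ and satisfies the assumptions of Lemma \ref{lem:exotic}. Composing the functor of that lemma with $-\otimes_RM$, we obtain an exact functor
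$$f\colon\h_d\Perf(K)\to\h_d\Perf(\Lambda).$$
It sends $K$ to $M$ and induces the homomorphism $K\to[M,M]$ just defined.

Put $T_n=\h_1\G(f)$. Since $d\geq 3$, Proposition \ref{prop:glue} shows that $\h_n\G(f)$ is an $n$-enhancement of $T_n$. The morphism groups of $T_n$ are rational vector spaces by \eqref{eq:comma}.

Let $P=j\Lambda$ and $E=(K,M,\mathrm{id})$. By \eqref{eq:comma},
$$\Hom(\Sigma^iE,E)=[\Sigma^iK,K],\qquad\Hom(jb,E)=[b,M].$$
The ring $\End(E)=K$ acts on $[b,M]$ through $f$. So conditions (a) and (b) of Proposition \ref{prop:obs} hold. The object $jY$ satisfies (c), by filtering the complex $Y$ by degree. The canonical map $Y\to M$ gives a morphism $g\colon jY\to E$ which satisfies (d). Hence $T_n$ has no $(n+2)$-enhancement.

Finally, let $\U$ be an ultrafilter. The ultrapower $K^\U$ is a field with derivations $\partial_i^\U$ satisfying $\partial_i^\U x_j=\delta_{ij}$. The ultrapowers of $\Lambda$, $S_1$ and $J$ are the algebra and the bimodules associated to this field. So the images of $P,E,jY$ and $g$ in $T_n^\U$ satisfy (a)--(d) over $K^\U$, and Proposition \ref{prop:obs} applies to $T_n^\U$ as well.
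\end{proof}

\section{Axioms for triangulated categories}\label{sec:ax}

\subsection{First-order laws}
The \emph{language of triangulated categories} has two sorts, for objects and morphisms. It has symbols for source, target, identities, composition, addition and $\Sigma$, and a predicate for distinguished triangles. Verdier's axioms are finitely many sentences in this language. For $1\leq n\leq\infty$, let $\Th_n$ be the set of sentences which hold in every triangulated category with an $n$-enhancement. By Theorem \ref{thm:antieau}(ii),
$$\Th_1\subseteq\Th_2\subseteq\cdots\subseteq\Th_\infty.$$

\begin{lemma}\label{lem:ks}
A triangulated category satisfies $\Th_n$ if and only if one of its ultrapowers has an $n$-enhancement.
\end{lemma}
\begin{proof}
One direction is \L o\'s's theorem. Conversely, a model $T$ of $\Th_n$ is elementarily equivalent to an ultraproduct $T'$ of categories with $n$-enhancements \cite[\S 4.1]{CK}. By the Keisler--Shelah theorem, elementarily equivalent structures have isomorphic ultrapowers \cite[Theorem 6.1.15]{CK}. Every ultrapower of $T'$ has an $n$-enhancement, by Proposition \ref{prop:ultra}.
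\end{proof}

\begin{theorem}\label{thm:ax}
The theories $\Th_n$ have the following properties.
\begin{itemize}
\item[(a)] $\Th_\infty=\bigcup_{n<\infty}\Th_n$.
\item[(b)] $\Th_n\neq\Th_{n+2}$ for every finite $n\geq 2$.
\item[(c)] Every finite subset of $\Th_\infty$ holds in some triangulated category which violates another sentence of $\Th_\infty$. In particular, $\Th_\infty$ is not finitely axiomatizable.
\end{itemize}
\end{theorem}
\begin{proof}
(a) Suppose that a sentence lies in no $\Th_n$ with $n$ finite. For each $n$, choose a stable $n$-category $\A_n$ such that the sentence fails in $\h_1\A_n$. For a nonprincipal ultrafilter $\U$, the ultraproduct $\prod_\U\A_n$ is a stable $\infty$-category by Proposition \ref{prop:ultra}. The sentence fails in its homotopy category.

(b) By Theorem \ref{thm:ex} and Lemma \ref{lem:ks}, the category $T_n$ satisfies $\Th_n$ and does not satisfy $\Th_{n+2}$.

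(c) By (a), a finite subset of $\Th_\infty$ is contained in $\Th_n$ for some finite $n\geq 2$. Take $T_n$.
\end{proof}

\begin{remark}
The proof shows more: no set of axioms, finite or infinite, which holds in all stable $n$-categories for one finite $n$ can imply $\Th_\infty$. Note that the theorem concerns axioms in the language above. It says nothing about notions which add further structure to a triangulated category.
\end{remark}

\subsection{Finite morphism sets}

\begin{theorem}\label{thm:finite}
Let $T$ be a triangulated category in which every set $\Hom(x,y)$ is finite. The following are equivalent:
\begin{itemize}
\item[(1)] $T$ is the homotopy category of a stable $\infty$-category.
\item[(2)] $T$ has an $n$-enhancement for every finite $n$.
\item[(3)] $T$ satisfies $\Th_\infty$.
\end{itemize}
\end{theorem}
\begin{proof}
The implications (1) $\Rightarrow$ (2) $\Rightarrow$ (3) follow from Theorems \ref{thm:antieau}(ii) and \ref{thm:ax}(a). Assume (3). By Lemma \ref{lem:ks}, there is an exact equivalence $T^\U\simeq\h_1\C$ for some ultrafilter $\U$ and some stable $\infty$-category $\C$. A finite set is equal to its ultrapower, so the diagonal functor $T\to T^\U$ is fully faithful. It is also exact. The full subcategory of $\C$ spanned by its essential image is therefore stable, and it is an enhancement of $T$.
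\end{proof}

\section{$K$-theory}\label{sec:K}

\subsection{Calkin categories}
For an $\infty$-category $\A$, let $\Seq(\A)$ be the full subcategory of presheaves of spaces on $\A$ which are colimits of sequences of representables. Its mapping spaces are
\begin{equation}\label{eq:seq}
\Map(\colim_ix_i,\colim_jy_j)\simeq\lim_i\colim_j\Map(x_i,y_j).
\end{equation}
If $\C$ is stable, then $\Seq(\C)$ is stable and has countable coproducts. Let $\Cal(\C)$ be the Verdier quotient $\Seq(\C)/\C$. This is the $\infty$-categorical form of the construction in \cite{Sc}.

Nonconnective $K$-theory is localizing and invariant under idempotent completion \cite{BGT}. It vanishes on $\Seq(\C)$ by the Eilenberg swindle. Hence $\KK(\Cal\C)\simeq\Sigma\KK(\C)$. Writing $(-)^\natural$ for the idempotent completion, we obtain
\begin{equation}\label{eq:neg}
\KK_{-j}(\C)\cong K_0\big((\h_1\Cal^j\C)^\natural\big),\qquad j\geq 0.
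\end{equation}

\begin{lemma}\label{lem:calk}
Let $\C$ and $\D$ be stable $\infty$-categories and let $n\geq 2$. An equivalence $\h_n\C\simeq\h_n\D$ induces an equivalence $\h_{n-1}\Cal(\C)\simeq\h_{n-1}\Cal(\D)$.
\end{lemma}
\begin{proof}
The functor $\Seq(\C)\to\Seq(\h_n\C)$ is essentially surjective, since sequences in $\h_n\C$ lift to $\C$. By \eqref{eq:seq}, its effect on mapping spaces is the limit of a tower of $n$-connected maps, and is therefore $(n-1)$-connected. So it becomes an equivalence on $\h_{n-1}$. We obtain $\h_{n-1}\Seq(\C)\simeq\h_{n-1}\Seq(\D)$.

The $\infty$-category $\Cal(\C)$ is the localization of $\Seq(\C)$ at the class $W$ of morphisms whose cone is a retract of an object of $\C$. An object $Z$ is such a retract if and only if $[Z,-]$ preserves countable coproducts. If $Z$ is the cone of $w$, there is an exact sequence
$$0\to\operatorname{coker}\,[w,\Sigma^{-1}-]\to[Z,-]\to\ker\,[w,-]\to 0.$$
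For any additive functor $G$, the map $\bigoplus_iG(V_i)\to G(\bigoplus_iV_i)$ is injective. So the middle term preserves countable coproducts if and only if both outer terms do. Thus $w\in W$ exactly when the kernel and cokernel of $[w,-]$ preserve countable coproducts.

This description depends only on the ordinary category $\h_1\Seq(\C)$, so our equivalence respects the classes $W$. Since $\h_{n-1}$ is a left adjoint, we have $\h_{n-1}(\A[W^{-1}])\simeq\h_{n-1}((\h_{n-1}\A)[W^{-1}])$ for every $\A$. The result follows.
\end{proof}

\subsection{Invariance of $K$-groups}

\begin{theorem}\label{thm:K}
Let $\C$ and $\D$ be stable $\infty$-categories and let $n\geq 2$. An equivalence of $n$-categories $\h_n\C\simeq\h_n\D$ induces isomorphisms $\KK_j(\C)\cong\KK_j(\D)$ for $-n<j<n$.
\end{theorem}
\begin{proof}
The equivalence preserves weak pushouts. So the case $0<j<n$ is \cite[Corollary 6.11]{Ra}. By Theorem \ref{thm:rec}, the induced equivalence $\h_1\C\simeq\h_1\D$ is exact. It extends to an exact equivalence of idempotent completions \cite{BS}, which gives the case $j=0$.

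Now let $0<j<n$ and consider $\KK_{-j}$. Applying Lemma \ref{lem:calk} $j$ times, we obtain an equivalence of additive categories
$$T=\h_1\Cal^j\C\simeq\h_1\Cal^j\D.$$
We have $K_0(T)=0$, because this group is a quotient of $K_0(\Seq(\Cal^{j-1}\C))=0$. By Thomason's classification of dense subcategories \cite[Lemma 2.2 and its proof]{Th}, the group $K_0(T^\natural)/K_0(T)$ is the quotient of the monoid of isomorphism classes of $T^\natural$ by the relation
$$x\sim y\iff x\oplus a\cong y\oplus b\ \text{ for some }a,b\in T.$$
Hence $K_0(T^\natural)$ depends only on the additive category $T$. Now apply \eqref{eq:neg}.
\end{proof}

\end{document}
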